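\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\reg}{\mathfrak{R}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
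\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Breather solutions for generalized BBM equations]{Breather solutions for generalized Benjamin--Bona--Mahony equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q53, 35B10; Secondary: 35A15, 35B40}
\keywords{BBM equation, breather, soliton resolution, dual variational method}

\begin{abstract}
We prove that the generalized Benjamin--Bona--Mahony equation $u_t-u_{xxt}+(u+f(u))_x=0$ has breathers, that is, real solutions which are periodic in time and localized in space. Consequently its solutions need not resolve into solitary waves and radiation. For $f(u)=|u|^{p-1}u$ with any $p>1$, every number in $(0,4\pi)$ is the minimal period of an exponentially decaying breather. In this range of periods, breathers of arbitrarily small $H^1$-norm exist exactly when $p<5$. The existence result also covers defocusing powers, all odd polynomials and an open class of nonlinearities without symmetry, and it extends to higher dimensions. For quadratic $f$ we show that no breather of period at most $4\pi$ exists. The construction adapts a reduction of Ohrem and Reichel for Maxwell's equations with retardation, and it uses neither integrability nor variable coefficients.
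\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the generalized Benjamin--Bona--Mahony (BBM) equation
\begin{equation}\label{eq:bbm}
 u_t-u_{xxt}+g(u)_x=0,\qquad g(u)=u+f(u),\qquad (x,t)\in\R^2,
\end{equation}
where $f\in C^1(\R)$ and $f(0)=f'(0)=0$. It is a standard model for long nonlinear dispersive waves \cite{BBM}. A quadratic $f$ gives the classical BBM equation and $f(u)=u^3$ gives the modified BBM equation. Solutions with data in $H^1(\R)$ are global, and their $H^1$-norm is conserved.

Since $0$ is an isolated zero of $g$, the only stationary solution in $H^1(\R)$ is $u=0$. Hence every solitary wave moves with nonzero speed. Linear waves disperse. A solution which resolves into solitary waves and radiation must therefore tend to zero on each bounded interval. The question we address is whether all solutions do so, and in particular whether \eqref{eq:bbm} has breathers. By a \emph{breather} we mean a real-valued solution $u\in C^1(\R;H^1(\R))$, $u\neq0$, which is periodic in time. We show that breathers exist for large classes of $f$, including the modified BBM equation.

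The mechanism is the following. Linear waves $\ee^{\ii(\xi x-\nu t)}$ have the frequency $\nu=\xi/(1+\xi^2)$, so that $|\nu|\le\frac12$. If the period $T$ is less than $4\pi$, then $\omega=2\pi/T$ and all its nonzero multiples lie outside this band. On the nonzero harmonics we can invert the operator $(1-\partial_x^2)\partial_t$. With $z=g(u)$, and with $\av{\cdot}$ denoting the time average, \eqref{eq:bbm} turns into
\begin{equation}\label{eq:reduced}
 u-\av u=K_0z,\qquad \av z=0,\qquad K_0=-\partial_t^{-1}\partial_x(1-\partial_x^2)^{-1}.
\end{equation}
The operator $K_0$ is symmetric, it is smoothing in both variables, and its norm on $L^2$ is $T/4\pi<1$. If $g$ is increasing and $G^*$ is the Legendre transform of its primitive, then \eqref{eq:reduced} is formally the Euler--Lagrange equation of
\[
 J(z)=\int\Bigl(G^*(z)-\tfrac12\,zK_0z\Bigr)\,\mathrm{d}(x,t),\qquad \av z=0 .
\]
We obtain breathers as mountain pass points of this functional, or of a variant of it if $g$ is not increasing.

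Let us describe what is known. For \eqref{eq:bbm} with a sufficiently high power, small localized solutions decay \cite{Albert}. Solitary waves and trains of solitary waves are stable under suitable hypotheses \cite{ElDikaMartel,MillerWeinstein}. Resolution into solitary waves and a dispersive tail is observed in computations \cite{BMR}, in line with the general soliton resolution conjecture, cf.\ \cite{Tao}. Kwak and Mu\~noz \cite{KwakMunoz} proved for power nonlinearities that small $H^1$-solutions decay outside any cone that is strictly larger than $-t/8\le x\le t$, which leaves open what happens on bounded intervals. Virial identities exclude breathers and other solutions of zero speed for several equations of Korteweg--de~Vries, Camassa--Holm and BBM type \cite{ACKM,MunozPonce}. For the classical BBM equation, travelling breathers were computed in \cite{CMH}, but these sit on a nonvanishing periodic background. We are not aware of an earlier construction of a localized breather of \eqref{eq:bbm} for any $f$.

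For real scalar equations with constant coefficients, breathers are usually regarded as a feature of integrable models such as the sine-Gordon and modified Korteweg--de~Vries equations. The sine-Gordon family is destroyed by almost all perturbations of the nonlinearity \cite{BMW,Denzler}, and small breathers are nongeneric for Klein--Gordon equations \cite{GGSZ}. See \cite{KowalczykMartel} for recent work on the $\phi^4$ model. The obstruction is that higher harmonics radiate. It can be removed by periodic coefficients with suitably placed spectral gaps \cite{BCLS}, and it is absent on lattices, where the linear spectrum is bounded \cite{AKK,MacKayAubry}. Our use of a bounded band is borrowed from the lattice theory.

The method comes from the work of Ohrem and Reichel \cite{OR} on Maxwell's equations with retarded material laws. There, too, a Fourier multiplier acts on the nonlinearity. They separate regular from singular time frequencies and divide the linear part by this multiplier on the regular ones. The quotient is symmetric, and its growth in the time frequency provides the local compactness needed for a mountain pass argument. Ohrem \cite{Ohrem} combined this reduction with a dual functional in an indefinite situation. In \eqref{eq:reduced} the gain in time, which in \cite{OR} is due to the retardation kernel, is supplied by the equation itself. The dual action goes back to Clarke and Ekeland \cite{ClarkeEkeland}. It was used in \cite{BCN} to deal with an infinite-dimensional kernel and in \cite{CES} to find homoclinic orbits. Our argument for minimality of the period is the one of \cite{AmbrosettiMancini,ClarkeEkeland}.

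\subsection{Examples}
We first state the results for powers and for polynomials. Both rest on the general Theorem~\ref{thm:main} below. A breather is called \emph{exponentially localized} if $|u(x,t)|\le C\ee^{-\beta|x|}$ for some $C,\beta>0$.

\begin{theorem}\label{thm:power}
Let $p>1$ and $f(s)=\sigma|s|^{p-1}s$ with $\sigma=\pm1$.
\begin{enumerate}[(a)]
\item For every $T\in(0,4\pi)$ there is an exponentially localized breather $u_T$ of period $T$. If $\sigma=1$, its minimal period is $T$.
\item If $\sigma=1$, then as $T\uparrow4\pi$ we have $\norm{u_T}_\infty\to0$ and
\[
 \sup_t\norm{u_T(\cdot,t)}_{H^1}\le C\,(4\pi-T)^{\frac1{p-1}-\frac14}.
\]
In particular there are breathers of arbitrarily small $H^1$-norm if $p<5$. For $p=3$ the breathers $u_T$ are smooth and tend to zero in every $H^j(\R)$.
\item If $\sigma=1$ and $p\ge5$, then the $H^1$-norms of all breathers of period at most $4\pi$ are bounded below by a positive constant.
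\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:poly}
Let $f\neq0$ be a real polynomial with $f(0)=f'(0)=0$. Assume that $f$ is odd or that $1+f'>0$ on $\R$. Then for every $T>0$ there are infinitely many smooth, exponentially localized breathers of period $T$, no two of which are translates of each other.
\end{theorem}

Theorem~\ref{thm:poly} applies for instance to the Gardner nonlinearity $f(s)=\alpha s^2+s^3$ with $\alpha^2<3$.

\subsection{Main theorem}
We write $\omega=2\pi/T$, $\T=\R/T\Z$ and $\Omega=\R\times\T$. The torus carries the normalized Lebesgue measure. Integrals and $L^r$-norms are taken over $\Omega$, or over $\R$ for functions of $x$ alone. The $k$-th harmonic of a function is its component along $\ee^{-\ii k\omega t}$, and an operator has the symbol $m_k(\xi)$ if it multiplies $\ee^{\ii(\xi x-k\omega t)}$ by this number.

\begin{theorem}\label{thm:main}
Assume the following.
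\begin{enumerate}
\item[(A1)] $f\in C^1(\R)$, $f(0)=f'(0)=0$, and for some $p>1$ the quotient $f'(s)/|s|^{p-1}$ has a finite nonzero limit as $|s|\to\infty$. Let $\sigma$ be the sign of this limit.
\item[(A2)] $f$ is odd, or $1+f'>0$ on $\R$.
\end{enumerate}
Then there is $T_0\in(0,4\pi]$ such that \eqref{eq:bbm} has an exponentially localized breather of period $T$ for every $T\in(0,T_0)$. Suppose in addition:
\begin{enumerate}
\item[(A3)] $\sigma f(s)/s$ is a strictly increasing function of $|s|$ on each of the two half-lines.
\end{enumerate}
Then one can take $T_0=4\pi$, and for $\sigma=1$ the breather has minimal period $T$.

If $f\in C^\infty(\R)$, then these breathers are smooth and all their derivatives decay exponentially in $x$.
\end{theorem}

\begin{remark}\label{rem:many}
Multiplicity follows as in \cite{OR}. Given any $T>0$, apply the theorem with the periods $T/n<T_0$. The resulting breathers are $T$-periodic. They are not stationary, so they have positive minimal periods, and these tend to zero. Hence infinitely many of them are distinct up to translation. This proves Theorem~\ref{thm:poly}, because the polynomials admitted there have odd degree and thus satisfy (A1).
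\end{remark}

\begin{remark}
Conditions (A1) and $1+f'>0$ persist if we add to $f$ any compactly supported function of small $C^1$-norm that vanishes at $0$ together with its derivative. So the existence of breathers for the modified BBM equation is stable under perturbations of the nonlinearity, in contrast to the sine-Gordon case.
\end{remark}

\begin{corollary}\label{cor:resolution}
Under {\rm(A1)} and {\rm(A2)} there is a solution $u\in C^1(\R;H^1(\R))$ of \eqref{eq:bbm} which has no decomposition
\[
 u(x,t)=\sum_{j=1}^NQ_j(x-x_j(t))+r(x,t)
\]
such that each $Q_j\in H^1(\R)\setminus\{0\}$ is the profile of a solitary wave of some speed $c_j$, and $x_j(t)/t\to c_j$ and $r(\cdot,t)\to0$ in $L^2_\loc(\R)$ as $t\to\infty$. If $f(s)=|s|^{p-1}s$ with $1<p<5$, its $H^1$-norm can be chosen arbitrarily small.
\end{corollary}

Indeed, all $c_j$ are nonzero, so such a decomposition forces $u(\cdot,t)\to0$ in $L^2_\loc(\R)$, and this fails for a breather.

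Some hypothesis like (A2) cannot be avoided, as the classical equation shows.

\begin{proposition}\label{prop:quadratic}
For $f(s)=\alpha s^2$, $\alpha\neq0$, there is no breather of period $T\le4\pi$.
\end{proposition}

We do not decide whether the classical equation has breathers of larger period, and the even powers $f(s)=s^4,s^6,\dots$ are not covered by our results.

Finally we consider, for $d\ge2$, the equation
\begin{equation}\label{eq:bbmd}
 u_t-\Delta u_t+\partial_{x_1}g(u)=0,\qquad (x,t)\in\R^d\times\R .
\end{equation}
Here a breather is a bounded, nonstationary, time-periodic solution in $C^1(\R;H^1(\R^d))$.

\begin{theorem}\label{thm:higher}
Let $d\ge2$.
\begin{enumerate}[(a)]
\item If $p<\frac{d+1}{d-1}$, then Theorem~\ref{thm:main} without its last sentence holds for \eqref{eq:bbmd}.
\item Let $f(s)=|s|^{p-1}s$ with $p>1$ and $(d-2)p<d+2$. Then every $T<4\pi$ sufficiently close to $4\pi$ is the minimal period of an exponentially localized breather of \eqref{eq:bbmd}.
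\end{enumerate}
\end{theorem}

Part (b) includes the cubic equation in two and three dimensions.

\subsection{Outline of paper}
Section~\ref{sec:var} introduces the reduced operator and the dual functional, and Section~\ref{sec:exist} produces a nonzero critical point. In Section~\ref{sec:reg} we establish its regularity and decay, which completes the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:power} and Proposition~\ref{prop:quadratic} are proved in Section~\ref{sec:small}. The changes needed for Theorem~\ref{thm:higher} are given in Section~\ref{sec:higher}.

\section{Variational problem}\label{sec:var}

In Sections~\ref{sec:var}--\ref{sec:reg} we assume (A1), (A2) and $0<T<4\pi$. We put $q=p+1$ and $q'=q/p\in(1,2)$. The set $\reg$ of regular frequencies consists of the odd integers if $f$ is odd, and of all nonzero integers otherwise. The projection $P$ onto the harmonics in $\reg$ is given by
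\[
 Pz=\tfrac12\bigl(z-z(\cdot,\cdot+\tfrac T2)\bigr)\qquad\text{or}\qquad Pz=z-\av z,
\]
respectively, so it is bounded on every $L^r$.

For $b\in\R$ with $|b|T<4\pi$ let $K_b$ be the operator whose symbol is zero for $k\notin\reg$ and equals
\[
 m^b_k(\xi)=\frac{m^0_k(\xi)}{1-b\,m^0_k(\xi)},\qquad m_k^0(\xi)=\frac{\xi}{k\omega(1+\xi^2)}
\]
for $k\in\reg$. Note that $|m^0_k|\le T/(4\pi|k|)$. The symbol is real, bounded and even in $(k,\xi)$. Hence $K_b$ is bounded and symmetric on real-valued $L^2$-functions. For $z\in L^2$ the function $v=K_bz$ is the unique $L^2$-solution of
\begin{equation}\label{eq:linear}
 v_t-v_{xxt}+bv_x+(Pz)_x=0,\qquad Pv=v .
\end{equation}

\begin{lemma}\label{lem:kernel}
Let $|b|T/4\pi\le\vartheta<1$. Then $K_b$ is the convolution on $\Omega$ with a kernel satisfying
\[
 |\calK_b(x,t)|\le CT\ee^{-\gamma|x|},
\]
where $C,\gamma>0$ depend only on $\vartheta$.
\end{lemma}

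\begin{proof}
We have $K_0=-\partial_t^{-1}P\,\partial_x(1-\partial_x^2)^{-1}$. The kernel of $\partial_t^{-1}P$ is a square wave or a sawtooth of height at most $T/2$, and the kernel of $\partial_x(1-\partial_x^2)^{-1}$ is $-\frac12\operatorname{sgn}(x)\ee^{-|x|}$. This settles the case $b=0$. In general
\[
 m^b_k-m_k^0=\frac{b\,(m^0_k)^2}{1-b\,m^0_k}.
\]
Choose $\gamma\in(0,\frac12)$, depending only on $\vartheta$, such that $|bm_k^0(\xi)|\le\frac{1+\vartheta}2$ on the complex strip $|\Im\xi|\le\gamma$. On this strip the difference above is holomorphic and bounded by $CTk^{-2}(1+|\xi|^2)^{-1}$. Shifting the contour shows that its inverse Fourier transform is at most $CTk^{-2}\ee^{-\gamma|x|}$, and we can sum over $k$.
\end{proof}

Next we split off a monotone part of $g$. For a number $\lambda>0$ we write
\begin{equation}\label{eq:split}
 g(s)=bs+\sigma h(s),\qquad h(s)=\sigma f(s)+\lambda s,\qquad b=1-\sigma\lambda .
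\end{equation}
Observe that (A3) implies $\sigma f'(s)\ge\sigma f(s)/s>0$ for $s\ne0$. We choose $\lambda$ as follows.
\begin{enumerate}[(i)]
\item If $1+f'>0$, then $\sigma=1$ and we take $\lambda=1$. Thus $b=0$ and $h=g$. This includes the case of (A3) with $\sigma=1$.
\item If (A3) holds with $\sigma=-1$, we take $\lambda=\omega-\frac12$. Then $b=\omega+\frac12<2\omega$.
\item In all other cases we fix $\lambda>\sup(-\sigma f')$ independently of $T$, and we only consider periods with $|b|T\le2\pi$.
\end{enumerate}
In each case $h'>0$, $h'(0)=\lambda$ and $|b|T<4\pi$. By (A2) we have $b=0$ unless $f$ is odd. We set $K=\sigma K_b$. For $k\in\reg$ and $\xi\ne0$ its symbol is $(\sigma/m_k^0-\sigma b)^{-1}$, where $|1/m^0_k|\ge2\omega>|b|$. This is positive exactly when $\sigma k\xi>0$, and its maximum is
\begin{equation}\label{eq:mstar}
 m^*=\frac1{2\omega-\sigma+\lambda}<\frac1\lambda .
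\end{equation}

Let $H$ and $H^*$ be the primitives of $h$ and $h^{-1}$ that vanish at $0$. They are convex, and $H^*(h(s))=sh(s)-H(s)$. With $\Phi(s)=\min\{s^2,|s|^{q'}\}$, assumption (A1) gives
\begin{equation}\label{eq:growth}
 H(s)\asymp s^2+|s|^q\asymp\Phi(h(s)),\qquad H^*(s)\asymp\Phi(s).
\end{equation}
We also need the function
\[
 W(s)=\tfrac12sh(s)-H(s)=\sigma\int_0^s\Bigl(\frac{f(s)}s-\frac{f(\tau)}\tau\Bigr)\tau\,\mathrm{d}\tau .
\]
It satisfies $W(s)=o(s^2)$ as $s\to0$, and $W(s)/|s|^q$ has a positive limit as $|s|\to\infty$. Under (A3) we have $W(s)>0$ for all $s\neq0$.

\begin{definition}
Let $Z=L^2(\Omega)+L^{q'}(\Omega)$, a reflexive space with dual $Z'=L^2(\Omega)\cap L^q(\Omega)$. On its closed subspace $X=\{z\in Z: Pz=z\}$ we define
\[
 J(z)=\int H^*(z)-\frac12\int zKz .
\]
\end{definition}

Put $\varrho(z)=\int\Phi(z)$. Cutting $z$ at height $1$ and using $\Phi(s+\tau)\le4\Phi(s)+4\Phi(\tau)$, we find
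\begin{equation}\label{eq:modular}
 \norm z_Z\le\varrho(z)^{1/2}+\varrho(z)^{1/q'},\qquad \varrho(z)\le4\norm z_Z^2+4\norm z_Z^{q'} .
\end{equation}
Every convergent sequence in $Z$ has a subsequence which converges almost everywhere and is dominated by an element of $Z$. By \eqref{eq:growth} and dominated convergence, $\varrho$ is therefore continuous on $Z$, and $z\mapsto h^{-1}(z)$ is continuous from $Z$ to $Z'$. The latter map also takes bounded sets to bounded sets.

\begin{lemma}\label{lem:mapping}
The operator $K$ is bounded from $Z$ to $Z'\cap L^\infty$, and each $Kz$ is uniformly continuous. If $z_n\rightharpoonup z$ in $Z$, then $Kz_n\to Kz$ at every point and in $L^q_\loc(\Omega)$.
\end{lemma}

\begin{proof}
The kernel belongs to $L^1\cap L^\infty$, so boundedness follows from Young's inequality. The value $Kz(x,t)$ is the pairing of $z$ with a translate of a fixed element of $Z'$. This gives uniform continuity and pointwise convergence. Local convergence in $L^q$ follows from the uniform bound.
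\end{proof}

\begin{lemma}\label{lem:critical}
We have $J\in C^1(X)$. If $z\in X$ and $u=h^{-1}(z)$, then
\begin{equation}\label{eq:derivative}
 J'(z)[Pw]=\int(Pu-Kz)\,w\quad(w\in Z),\qquad J(z)-\tfrac12J'(z)[z]=\int W(u).
\end{equation}
If $J'(z)=0$, then $Pu=Kz$ and $u$ solves \eqref{eq:bbm} in the sense of distributions.
\end{lemma}

\begin{proof}
Differentiability and \eqref{eq:derivative} follow from the preceding facts. Let $J'(z)=0$. Then $v=Pu$ equals $\sigma K_bz$. Equation \eqref{eq:linear} extends to $z\in Z$ by density and gives $v_t-v_{xxt}+bv_x+\sigma h(u)_x=0$. If $f$ is odd, so is $h^{-1}$, and hence $v=u$. Otherwise $b=0$ and $v_t=u_t$. In both cases \eqref{eq:split} yields \eqref{eq:bbm}.
\end{proof}

If $f$ is not odd, the time average of $u$ does not appear in the equation $Pu=Kz$. It is controlled through the constraint $\av z=0$ instead.

\begin{lemma}\label{lem:mean}
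Let $z\in X$ and $u=h^{-1}(z)$. Then $\av{H(u)}\le\av{H(Pu)}$ for almost every $x$, and $\norm u_q\le C\norm{Pu}_q$.
\end{lemma}

\begin{proof}
If $f$ is odd, then $Pu=u$. Otherwise convexity gives $H(Pu)\ge H(u)-z\av u$, and the first claim follows by averaging. Let $a(x)=\norm{Pu(x,\cdot)}_{L^q(\T)}$. Jensen's inequality and \eqref{eq:growth} give $H(\av u)\le\av{H(Pu)}\le C(a^2+a^q)$. Thus $|\av u|\le Ca$, which proves the second claim.
\end{proof}

\section{Existence of critical points}\label{sec:exist}

Let $\Gamma$ be the set of continuous paths $\zeta\colon[0,1]\to X$ with $\zeta(0)=0$ and $J(\zeta(1))<0$, and let
\[
 c_T=\inf_{\zeta\in\Gamma}\,\max_{s\in[0,1]}J(\zeta(s)).
\]
The aim of this section is the following result.

\begin{theorem}\label{thm:critical}
If $T$ is sufficiently small, or if {\rm(A3)} holds and $T<4\pi$, then $J$ has a critical point $z\neq0$. Under {\rm(A3)} it satisfies $J(z)\le c_T$. If moreover $\sigma=1$, then $z$ does not have the period $T/n$ for any integer $n\ge2$.
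\end{theorem}

By \eqref{eq:mstar} we can fix $\delta,r>0$ such that
\begin{equation}\label{eq:nearzero}
 h^{-1}(s)/s\ge m^*+2\delta\qquad\text{for }0<|s|\le r .
\end{equation}
For $z\in Z$ put $z^\flat=z\one_{\{|z|\le r\}}$ and $z^\sharp=z-z^\flat$. Then $\varrho(z)\asymp\norm{z^\flat}_2^2+\norm{z^\sharp}_{q'}^{q'}$. Plancherel's theorem and Lemma~\ref{lem:mapping} show that
\begin{equation}\label{eq:form}
\begin{split}
 \int zKz&\le m^*\norm{z^\flat}_2^2+C\norm{z^\flat}_2\norm{z^\sharp}_{q'}+C\norm{z^\sharp}_{q'}^2\\
 &\le(m^*+\delta)\norm{z^\flat}_2^2+C\norm{z^\sharp}_{q'}^2 .
\end{split}
\end{equation}

\begin{proposition}\label{prop:mp}
We have $0<c_T<\infty$, and there is a sequence $(z_n)$ in $X$ with $J(z_n)\to c_T$ and $J'(z_n)\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq:growth}, \eqref{eq:nearzero} and \eqref{eq:form},
\[
 J(z)\ge\tfrac\delta2\norm{z^\flat}_2^2+c\norm{z^\sharp}_{q'}^{q'}-C\norm{z^\sharp}_{q'}^2 .
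\]
As $q'<2$, there is $\varrho_0>0$ such that $J(z)\ge c\varrho(z)$ whenever $\varrho(z)\le\varrho_0$. Every path in $\Gamma$ therefore meets the set $\{\varrho=\varrho_0\}$, and $c_T\ge c\varrho_0$.

Take a Schwartz function $\varphi\neq0$ whose Fourier transform is supported in $\{\sigma\xi>0\}$, and let $z=\Re(\varphi(x)\ee^{-\ii\omega t})$. Then $z\in X$ and $\int zKz>0$. Hence $J(sz)\le Cs^{q'}-cs^2<0$ for large $s$, and $\Gamma$ is not empty. The set $\Gamma$ is invariant under deformations that fix $\{J\le c_T/2\}$. So the quantitative deformation lemma \cite[Lemma~2.3]{Willem} provides the sequence, exactly as in the mountain pass theorem.
\end{proof}

For this sequence let $u_n=h^{-1}(z_n)$. By \eqref{eq:derivative},
\begin{equation}\label{eq:ps}
 Pu_n=Kz_n+e_n,\quad \norm{e_n}_{Z'}\to0,\qquad \int W(u_n)=c_T+o(1)+o(\norm{z_n}_Z).
\end{equation}

\begin{lemma}\label{lem:bounded}
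If $T$ is sufficiently small, or if {\rm(A3)} holds, then $(z_n)$ is bounded in $Z$.
\end{lemma}

\begin{proof}
\emph{Part 1:} Assume (A3). Then $W\ge0$, and $W(s)\ge c|h(s)|^{q'}$ whenever $|h(s)|>r$. Thus \eqref{eq:ps} gives
\[
 \norm{z_n^\sharp}_{q'}^{q'}\le C+o(\norm{z_n}_Z).
\]
On the other hand, \eqref{eq:nearzero}, \eqref{eq:ps} and \eqref{eq:form} yield
\[
 (m^*+2\delta)\norm{z_n^\flat}_2^2\le\int u_nz_n\le(m^*+\delta)\norm{z_n^\flat}_2^2+C\norm{z_n^\sharp}_{q'}^2+o(\norm{z_n}_Z).
\]
It follows that $\norm{z_n}_Z\le C\norm{z_n^\sharp}_{q'}+o(1)$. Since $q'>1$, the two bounds together prove the claim.

\emph{Part 2:} Assume that (A3) fails and that $T\le1$. We are in case (i) or (iii), so $h$ does not depend on $T$ and Lemma~\ref{lem:kernel} applies with $\vartheta=\frac12$. Accordingly, the constants $c,C$ in this part do not depend on $T$. The behaviour of $W$ at $0$ and at infinity gives
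\begin{equation}\label{eq:Wlower}
 W(s)\ge c\,\Phi(h(s))-C\min\{s^2,1\}.
\end{equation}
By Lemma~\ref{lem:kernel} we have $|Kz_n(x,t)|\le V_n(x)$, where $V_n=CT\,\ee^{-\gamma|\cdot|}*\av{|z_n|}$. We claim that
\[
 \av{\min\{u_n^2,1\}}\le C\min\{V_n^2,1\}+C\av{e_n^2+|e_n|^q}
\]
for almost every $x$. This is trivial where $V_n\ge1$. Where $V_n<1$ it follows from $\av{u_n^2}\le C\av{H(Kz_n+e_n)}$, which is a consequence of Lemma~\ref{lem:mean}.

Write $V_n=V_{n,1}+V_{n,2}$ according to the parts of $z_n$ on $\{|z_n|\le1\}$ and on $\{|z_n|>1\}$. Young's inequality gives
\[
 \int_\R\min\{V_n^2,1\}\,\mathrm{d}x\le4\norm{V_{n,1}}_2^2+4\norm{V_{n,2}}_{q'}^{q'}\le CT^{q'}\varrho(z_n).
\]
We insert these estimates into \eqref{eq:Wlower} and use \eqref{eq:ps} to get
\[
 (c-CT^{q'})\,\varrho(z_n)\le c_T+o(1)+o(\norm{z_n}_Z).
\]
For small $T$ the claim now follows from \eqref{eq:modular}.
\end{proof}

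\begin{lemma}\label{lem:limit}
If $(z_n)$ is bounded, then $J$ has a critical point $z\neq0$. Under {\rm(A3)} it satisfies $J(z)\le c_T$.
\end{lemma}

\begin{proof}
\emph{Part 1:} We find a nonzero weak limit. The sequence $(u_n)$ is bounded in $Z'$, and $\int W(u_n)\to c_T>0$. For each $\eta>0$ we have $|W(s)|\le\eta s^2+C_\eta|s|^q$, so $\liminf\norm{u_n}_q>0$. By Lemma~\ref{lem:mean} and \eqref{eq:ps},
\begin{equation}\label{eq:nonvanishing}
 \liminf_{n\to\infty}\norm{Kz_n}_q>0 .
\end{equation}
As $(Kz_n)$ is bounded in $L^2$, this implies $\liminf\norm{Kz_n}_\infty>0$. The functional is invariant under translations in $x$ and $t$. After translating $z_n$ and passing to a subsequence, we may assume that $|Kz_n(0,0)|\ge c>0$ and $z_n\rightharpoonup z$ in $X$. Lemma~\ref{lem:mapping} gives $Kz(0,0)\neq0$, and hence $z\neq0$.

\emph{Part 2:} We show that $z$ is a critical point. Let $u=h^{-1}(z)$ and let $\chi=\chi(x)$ be the indicator function of a bounded interval. The functions $\chi(z_n-z)$ lie in $X$ and tend to zero weakly in $L^{q'}$. By \eqref{eq:ps} and Lemma~\ref{lem:mapping},
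\[
 \int\chi\,(u_n-u)(z_n-z)=\int\chi\,(Kz_n+e_n-Pu)(z_n-z)\to0 .
\]
The integrand on the left is nonnegative and $h^{-1}$ is strictly increasing. Hence a subsequence satisfies $z_n\to z$ and $u_n\to u$ almost everywhere in $\Omega$. It follows that $u_n\rightharpoonup u$ in $Z'$, and \eqref{eq:ps} gives $Pu=Kz$. Under (A3) we have $W\ge0$, so Fatou's lemma yields $J(z)=\int W(u)\le c_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Only the last assertion remains to be shown. Assume (A3) and $\sigma=1$, so that $K=K_0$. The quotient $h^{-1}(s)/s$ decreases with $|s|$ on each half-line. Therefore $s^{-1}\frac{\mathrm d}{\mathrm ds}J(sz)$ is decreasing for $s>0$. It vanishes at $s=1$, and so $J(sz)\le J(z)\le c_T$ for all $s\ge0$.

Suppose that $z$ has the period $T/n$ with $n\ge2$, and put $w(x,t)=z(x,t/n)$. Then $w\in X$, because $nk\in\reg$ implies $k\in\reg$. From $m^0_k=n\,m^0_{nk}$ we obtain
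\[
 J(sw)=J(sz)-\frac{n-1}2\,s^2\int zKz,\qquad\text{where}\quad\int zKz=\int z\,h^{-1}(z)>0 .
\]
Thus $J(sw)<c_T$ for all $s\ge0$, and $J(sw)\to-\infty$ as $s\to\infty$. This contradicts the definition of $c_T$.
\end{proof}

\section{Regularity and decay}\label{sec:reg}

Let $z\neq0$ be a critical point of $J$, and set $u=h^{-1}(z)$ and $v=Pu=Kz$. We first express $u$ in terms of $v$. For $y\in C(\T)$ there is exactly one number $\calM(y)$ such that
\[
 \av{h(y+\calM(y))}=0 .
\]
We have $\calM(0)=0$, and monotonicity of $h$ shows that $|\calM(y_1)-\calM(y_2)|\le\norm{y_1-y_2}_\infty$. Since $u-v$ does not depend on $t$ and $\av z=0$, we have
\begin{equation}\label{eq:uv}
 u(x,t)=v(x,t)+\calM(v(x,\cdot)).
\end{equation}
By Lemma~\ref{lem:mapping}, $u$ is therefore bounded and uniformly continuous. As $u\in L^2$, the function $U(x)=\max_t|u(x,t)|$ tends to zero as $|x|\to\infty$. Also $g(u)\in L^2$ and $Pg(u)=g(u)$.

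\begin{proposition}\label{prop:H1}
The function $u$ is an exponentially localized breather, and
\begin{equation}\label{eq:H1}
 \sup_t\norm{u(\cdot,t)}_{H^1}\le2T\norm{g(u)}_2 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Part 1:} By Lemma~\ref{lem:critical},
\begin{equation}\label{eq:ut}
 u_t=v_t=-\partial_x(1-\partial_x^2)^{-1}g(u),
\end{equation}
so $\norm{v_t}_{L^2(\T;H^1)}\le\norm{g(u)}_2$. Since $\av v=0$, it follows that $v\in C(\T;H^1)$ with norm at most $T\norm{g(u)}_2$. The function $\mu(x)=\calM(v(x,\cdot))$ satisfies $|\mu(x)|\le T\norm{v_t(x,\cdot)}_{L^2(\T)}$ and
\[
 |\mu(x+y)-\mu(x)|\le T\norm{v_t(x+y,\cdot)-v_t(x,\cdot)}_{L^2(\T)} .
\]
Taking difference quotients we get $\norm\mu_{H^1}\le T\norm{g(u)}_2$. This proves \eqref{eq:H1} and $u\in C(\T;H^1)$. Hence $g(u)\in C(\T;L^2)$, and \eqref{eq:ut} gives $u\in C^1(\T;H^1)$.

\emph{Part 2:} We have $g(u)=Pg(u)=v+Pf(u)$. So $v$ solves \eqref{eq:linear} with $b=1$ and with $f(u)$ in place of $z$. Since $T<4\pi$, this means $v=K_1f(u)$. By \eqref{eq:uv} and Lemma~\ref{lem:kernel},
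\[
 U(x)\le2\max_t|v(x,t)|\le\int_\R\ee^{-\gamma|x-y|}\eta(y)U(y)\,\mathrm{d}y
\]
for some $\gamma>0$ and a bounded function $\eta\ge0$. Because $f'(0)=0$, we can take $\eta(y)\to0$ as $|y|\to\infty$. Let $\beta=\gamma/2$ and $w_n(x)=\min\{\ee^{\beta|x|},n\}$. Then $w_n(x)\le\ee^{\beta|x-y|}w_n(y)$. Choose $R$ such that $\eta(y)\le\beta/4$ for $|y|\ge R$. Splitting the integral at $|y|=R$ gives
\[
 \norm{w_nU}_\infty\le\tfrac12\norm{w_nU}_\infty+C
\]
with $C$ independent of $n$. Letting $n\to\infty$ we obtain $U(x)\le2C\ee^{-\beta|x|}$.
\end{proof}

\begin{proposition}\label{prop:smooth}
If $f\in C^\infty(\R)$, then $u$ is smooth and all its derivatives decay exponentially in $x$.
\end{proposition}

\begin{proof}
Since $h'>0$, the implicit function theorem shows that $\calM$ is smooth on $C(\T)$. Let $Y_j=\{y\in C^j(\T):Py=y\}$. The map
\[
 N(y)=\partial_t^{-1}Pg(y+\calM(y))
\]
is smooth from $Y_j$ to $Y_{j+1}$, and $N(0)=0$. We regard $v$ as a function of $x$ with values in $Y_0$ and put $\psi=\frac12\ee^{-|\cdot|}*N(v)$. Then \eqref{eq:ut} becomes
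\begin{equation}\label{eq:ode}
 \psi_x=-v,\qquad v_x=N(v)-\psi .
\end{equation}
Suppose that $v$ is continuous and exponentially decaying with values in $Y_j$. Then $N(v)$ has these properties in $Y_{j+1}$, and hence so do $\psi$ and $v=-\psi_x$. By Proposition~\ref{prop:H1} and induction they hold for all $j$. Now \eqref{eq:ode} is an ordinary differential equation in $Y_j\times Y_j$ with a smooth vector field that vanishes at the origin. Each $x$-derivative of $(\psi,v)$ is thus a smooth function of $(\psi,v)$ vanishing at the origin, and it decays exponentially. The claim follows from \eqref{eq:uv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:critical} with Propositions~\ref{prop:H1} and~\ref{prop:smooth}. The function $z=h(u)$ is continuous, nonzero and of zero time average. So $z$ and $u$ have a minimal period of the form $T/n$. Under (A3) with $\sigma=1$, Theorem~\ref{thm:critical} gives $n=1$.
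\end{proof}

\section{Small breathers and nonexistence}\label{sec:small}

Let $u$ be any breather of period $T$, for any $f$, and let $z=g(u)$. Averaging \eqref{eq:bbm} in time shows that $\av z$ is constant, hence zero. So \eqref{eq:reduced} holds, where $K_0$ has the symbol $m^0_k$ for all $k\neq0$. We multiply by $z$ and use $u=z-f(u)$ to obtain
\begin{equation}\label{eq:Q}
 Q(z):=\int\bigl(z^2-zK_0z\bigr)=\int z\,f(u).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
The powers satisfy (A1)--(A3), so (a) is a special case of Theorem~\ref{thm:main}. From now on let $\sigma=1$.

\emph{Part (b):} Put $\eps^2=1-T/4\pi$. We first estimate $c_T$. For $0\le s\le1$ we have $h^{-1}(s)\ge s/2$, and thus $h^{-1}(s)=s-f(h^{-1}(s))\le s-(s/2)^p$. Consequently
\[
 H^*(s)\le\tfrac12s^2-c|s|^q\qquad\text{for }|s|\le1 .
\]
Furthermore,
\begin{equation}\label{eq:symbol}
 1-m_1^0(\xi)=\frac{(\xi-1)^2+2\eps^2\xi}{1+\xi^2}\le(\xi-1)^2+\eps^2 .
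\end{equation}
Fix a real Schwartz function $\varphi\neq0$ with $|\varphi|\le1$, and let $w=\varphi(\eps x)\cos(x-\omega t)$. By \eqref{eq:symbol} we have $Q(w)\le C\eps$, and so
\[
 J(sw)\le\eps^{-1}\bigl(C\eps^2s^2-cs^q\bigr)\qquad\text{for }0\le s\le1 .
\]
For small $\eps$ the right-hand side is negative at $s=1$. Maximizing over $s$ gives
\begin{equation}\label{eq:level}
 c_T\le C\eps^{\frac4{p-1}+1}.
\end{equation}

Now let $z$ be the critical point from Theorem~\ref{thm:critical} and $u=u_T=h^{-1}(z)$. Then $(\frac12-\frac1q)\norm u_q^q=J(z)\le c_T$. Since $f$ is odd, $u=K_0(u+f(u))$. Lemma~\ref{lem:kernel} and H\"older's inequality give
\[
 \norm u_\infty\le C\bigl(\norm u_q+\norm u_q^p\bigr)\to0\qquad\text{as }\eps\to0 .
\]
The $L^2$-norm of $K_0$ is $1-\eps^2$. For small $\eps$, \eqref{eq:Q} therefore yields
\[
 \eps^2\norm z_2^2\le Q(z)\le2\norm u_q^q\le Cc_T .
\]
Together with \eqref{eq:H1} and \eqref{eq:level} we obtain $\sup_t\norm{u}_{H^1}\le C\eps^{\frac2{p-1}-\frac12}$, as claimed. For $p=3$ the identity $u=K_0g(u)$ gives $\sup_t\norm u_{H^{j+1}}\le C\sup_t\norm{u+u^3}_{H^j}$. By induction all $H^j$-norms tend to zero.

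\emph{Part (c):} Let $u$ be a breather of period $T\le4\pi$ and $z=g(u)$. Uniformly in $T$ we have
\[
 1-m^0_k\ge\tfrac12\quad\text{for }|k|\ge2,\qquad 1-m_1^0(\xi)\ge c\min\{1,(\xi-1)^2\}.
\]
Fix a smooth compactly supported cutoff in $\xi$ which equals $1$ near $\xi=1$. Applying it to the first harmonic of $z$ gives a decomposition
\[
 z=2\Re\bigl(a(x)\ee^{\ii(x-\omega t)}\bigr)+w
\]
with
\[
 \norm{a'}_2^2+\norm w_2^2\le CQ(z),\qquad\norm a_2\le C\norm z_2,\qquad\norm w_\infty\le C\norm z_\infty .
\]
We have $|u|\le|z|$ and $p\ge5$. So \eqref{eq:Q} and the Gagliardo--Nirenberg inequality $\norm a_6^6\le C\norm a_2^4\norm{a'}_2^2$ imply
\[
 Q(z)\le\norm z_\infty^{p-5}\int z^6\le C\norm z_\infty^{p-5}\bigl(\norm z_2^4+\norm z_\infty^4\bigr)\,Q(z).
\]
If the conserved $H^1$-norm of $u$ is below a constant depending only on $p$, then $Q(z)=0$. This forces $a=0$ and $w=0$, and hence $u=0$.
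\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadratic}]
After rescaling $u$ we may assume $\alpha=\frac12$. Let $u$ be a breather of period $T\le4\pi$, and put $z=u+\frac12u^2$. Then $z\ne0$, because $u$ is continuous, nonzero and vanishes at infinity. Let $\phi$ be the time primitive of $z$ with $\av\phi=0$. From $(1+u)^2=1+2\phi_t$ and Wirtinger's inequality we get
\[
 \int(1+u)^2\phi^2=\int\phi^2\le\omega^{-2}\norm z_2^2\le4\norm z_2^2 .
\]
Equation \eqref{eq:bbm} gives $\norm{u_t}_2<\frac12\norm z_2$, since $|\xi|/(1+\xi^2)<\frac12$ for almost all $\xi$. Integrating by parts in time, we arrive at the contradiction
\[
 \norm z_2^2=-\int\phi\,(1+u)\,u_t\le2\norm z_2\norm{u_t}_2<\norm z_2^2 .\qedhere
\]
\end{proof}

\section{Modifications for higher dimensions}\label{sec:higher}

For \eqref{eq:bbmd} we take $\Omega=\R^d\times\T$ and $m^0_k(\xi)=\xi_1/(k\omega(1+\xi\cdot\xi))$. The range of this symbol is the same as before, so the choice of $\lambda$ and \eqref{eq:mstar} are unchanged. The difference is that the kernel of $K_b$ is no longer bounded. Lemma~\ref{lem:kernel} is replaced by the following statement.

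\begin{lemma}\label{lem:kerneld}
Let $|b|T/4\pi\le\vartheta<1$. Then $|\calK_b(x,t)|\le T\kappa(x)$, where $\ee^{\gamma|x|}\kappa\in L^r(\R^d)$ for all $1\le r<\frac d{d-1}$. The function $\kappa$ and the number $\gamma>0$ depend only on $\vartheta$ and $d$.
\end{lemma}

\begin{proof}
The kernel of $\partial_{x_1}(1-\Delta)^{-1}$ is bounded by $\kappa_0(x)=C|x|^{1-d}\ee^{-|x|/2}$. We expand
\[
 m_k^b=\sum_{j=1}^db^{j-1}(m_k^0)^j+\frac{b^d(m_k^0)^{d+1}}{1-b\,m_k^0}.
\]
The kernel of the $j$-th term is bounded by $CT$ times the $j$-fold convolution of $\kappa_0$. By Young's inequality this function has the required integrability if $\gamma<\frac12$. For small $\gamma$ the last term is holomorphic on the tube $|\Im\xi|\le2\gamma$ and bounded there by $CT|k|^{-d-1}(1+|\xi|)^{-d-1}$. Its kernel is therefore at most $CT\ee^{-2\gamma|x|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}(a)]
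\emph{Part 1:} We adapt Sections~\ref{sec:var} and~\ref{sec:exist}. The assumption on $p$ means that $\frac q2<\frac d{d-1}$. So the kernel of $K$ lies in $L^1\cap L^{q/2}$, and $K\colon Z\to Z'$ is bounded by Young's inequality. Let $K^{(j)}$ be obtained by multiplying the kernel with $\one_{\{\kappa\le j\}}$. Lemma~\ref{lem:mapping} holds for each $K^{(j)}$, and $K^{(j)}\to K$ in the norm of operators from $Z$ to $Z'$. Hence $z_n\rightharpoonup z$ still implies $Kz_n\to Kz$ in $L^q_\loc$.

In Proposition~\ref{prop:mp} we use the half-space $\{\sigma\xi_1>0\}$. In Lemma~\ref{lem:bounded} we take $V_n=T\kappa*\av{|z_n|}$, and only $\kappa\in L^1$ is needed there. In Lemma~\ref{lem:limit}, the bound \eqref{eq:nonvanishing} implies the same bound for some $K^{(j)}$, and we choose the translations such that $|K^{(j)}z_n(0,0)|\ge c$. The weak limit is then nonzero. The other arguments of these two sections do not depend on the dimension, so Theorem~\ref{thm:critical} holds.

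\emph{Part 2:} We show that $u=h^{-1}(z)$ is bounded for a critical point $z$. Since $\av{h(u)}=0$, the function $u(x,\cdot)$ cannot have a strict sign, and thus $|\av u|\le\norm{Pu(x,\cdot)}_{L^\infty(\T)}$. It follows that $U(x)=\norm{u(x,\cdot)}_{L^\infty(\T)}$ satisfies
\[
 U\le2T\kappa*\av{|z|}\le C\kappa*(U+U^p).
\]
The first inequality gives $U\in L^2\cap L^q$. Fix $\theta$ with $\frac{p-1}q<\theta<\frac1d$, so that $\kappa\in L^1\cap L^{1/(1-\theta)}$. If $U\in L^s$ with $q\le s<\infty$, the second inequality gives $U\in L^{\tilde s}$ with $1/\tilde s=\max\{p/s-\theta,0\}$. Each such step reaches $\tilde s=\infty$ or lowers $1/s$ by at least $\theta-\frac{p-1}q$. Hence $U\in L^\infty$.

Now $z$ is bounded and the kernel is integrable, so $v=Kz$ is uniformly continuous. Therefore \eqref{eq:uv} holds and $U(x)\to0$ as $|x|\to\infty$. The proof of Proposition~\ref{prop:H1} then applies, with $\kappa$ in place of $\ee^{-\gamma|\cdot|}$ and with $R$ chosen such that $\eta(y)\norm{\ee^{\beta|\cdot|}\kappa}_1\le\frac12$ for $|y|\ge R$. We conclude as in the proof of Theorem~\ref{thm:main}.
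\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}(b)]
Choose $\tilde p\in(1,p]$ with $\tilde p<\frac{d+1}{d-1}$, and put $\tilde q=\tilde p+1$. Let $\tilde f$ be the odd function which equals $f$ on $[-1,1]$ and is given by
\[
 \tilde f(s)=1+\frac p{\tilde p}\,(s^{\tilde p}-1)\qquad\text{for }s\ge1 .
\]
It satisfies (A1)--(A3) with the exponent $\tilde p$ and $\sigma=1$. For each $T<4\pi$, part (a) and its proof provide an exponentially localized breather $u$ of the equation with $\tilde f$. It has minimal period $T$ and satisfies $\int W(u)\le c_T$, where $W$ and $c_T$ refer to $\tilde f$. It suffices to show that $\norm u_\infty\le1$ for $T$ close to $4\pi$.

The proof of \eqref{eq:level} only involves the nonlinearity on $[-1,1]$, and \eqref{eq:symbol} becomes $1-m^0_1(\xi)\le|\xi-e_1|^2+\eps^2$ with $e_1=(1,0,\dots,0)$. With the test function $\varphi(\eps x)\cos(x_1-\omega t)$ we find
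\[
 c_T\le C\eps^{\frac4{p-1}+2-d}.
\]
This tends to zero as $T\uparrow4\pi$, because $(d-2)p<d+2$.

Let $0<\eta\le1$ and $E=\{|u|>\eta\}$. Then $\int_E|u|^{\tilde q}\le C_\eta c_T$, and $z=u+\tilde f(u)$ satisfies $|z|\le2\eta+C_\eta|u|^{\tilde p}\one_E$. We have $u=K_0z$, and the kernel of $K_0$ is bounded in $L^1\cap L^{\tilde q/2}$ uniformly in $T$. H\"older's inequality gives
\[
 \norm u_\infty\le C\eta+C_\eta\,c_T^{(\tilde p-1)/\tilde q}\,\norm u_\infty
\]
with $C$ independent of $\eta$. Since $\norm u_\infty$ is finite and $\eta$ is arbitrary, it follows that $\norm u_\infty\to0$ as $T\uparrow4\pi$.
\end{proof}

\end{document}
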